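\documentclass[reqno]{amsproc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\kk}{\Bbbk}
\newcommand{\mm}{\mathfrak m}
\newcommand{\OO}{\mathscr O}
\newcommand{\GG}{\mathscr G}
\newcommand{\YY}{\mathscr Y}
\newcommand{\Sch}{\mathbb S}
\newcommand{\by}{\mathbf y}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{mainA}{Theorem \ref{mainthm}}
\newtheorem*{mainB}{Theorem \ref{algthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Asymptotic Toral Rank]{An Asymptotic Toral Rank Theorem for Actions of Small Cohomogeneity}
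\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an asymptotic form of Halperin's Toral Rank Conjecture. If an $n$-torus acts almost freely on $X$ with orbit space of dimension at most $2s+1$, where $1\le s\le n$, then the total Betti number of $X$ is at least $2^n\bigl(s/(1024n)\bigr)^{s/2}$. Thus the conjectured bound $2^n$ holds up to a polynomial factor in every fixed cohomogeneity, and up to a factor $2^{o(n)}$ in cohomogeneity $o(n)$. The same method determines, up to a factor $C^s$, the least rank of a free complex in characteristic zero whose homology has total Loewy length at most $s+1$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Halperin's Toral Rank Conjecture \cite{Hal} predicts that a finite complex $X$ with an almost free action of the torus $T=(S^1)^n$ satisfies $\dim H^*(X;\QQ)\ge 2^n$. The published lower bounds for arbitrary actions that we know of are linear in $n$; see \cite{AP,Am}.

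The conjecture has an algebraic counterpart. It asks whether a finite free complex over an $n$-dimensional regular local ring, with non-zero homology of finite length, must have total rank at least $2^n$; see \cite{ABI}. Walker \cite{Wa} proved this for resolutions of modules away from characteristic two. Amann and Zoller \cite{AZ} used his theorem to prove Halperin's conjecture under formality hypotheses, for instance when $X/T$ is formal. In characteristic two, VandeBogert \cite{VdB} has recently proved the bound for all complexes.

In characteristic zero the algebraic statement is false. Iyengar and Walker \cite{IW} found complexes of rank about $2^n/\sqrt n$ whose homology consists of two copies of the residue field. This leaves two problems. The first is to find how far below $2^n$ the rank can fall. The second is to decide whether $2$ is at least the correct base of the exponential for torus actions.

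We solve the second problem when the dimension of the orbit space is small compared with $n$. No formality or connectivity is assumed.

\begin{mainA}
Let $T=(S^1)^n$, and let $X$ be a non-empty finite $T$-CW complex with finite isotropy groups. Suppose that $H^i(X/T;\QQ)=0$ for $i>2s+1$, where $1\le s\le n$. Then
\[
\dim H^*(X;\QQ)\ \ge\ 2^n\Bigl(\frac{s}{1024\,n}\Bigr)^{s/2}.
\]
\end{mainA}

In particular, closed manifolds of dimension $n+o(n)$ with smooth almost free $T$-actions have total Betti number at least $2^{n-o(n)}$. We do not prove the exact bound $2^n$ in general. We obtain it in fixed cohomogeneity and large rank as soon as one Betti number of $X/T$ exceeds a constant multiple of $n^{s/2}$ (Corollary~\ref{cor:exact}).

For the first problem we give matching upper and lower bounds. The \emph{Loewy length} of a module over a local ring is the least $k$ such that the $k$th power of the maximal ideal kills it. The \emph{total Loewy length} of a complex is the sum of the Loewy lengths of its homology modules.

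\begin{mainB}
Let $A$ be a regular local ring of dimension $n$ containing $\QQ$, and let $1\le s\le n$. Let $F=(F_0\leftarrow F_1\leftarrow\cdots)$ be a minimal finite free complex with $F_0\ne0$ and total Loewy length at most $s+1$.
\begin{enumerate}
\item For $0\le m\le n$ we have $\rank F_m\ge \rank F_0\cdot\binom nm\big/\binom{m+s}{s}$.
\item The total rank of $F$ is at least $2^n\bigl(s/(1024n)\bigr)^{s/2}$.
\item Some such $F$ has total rank at most $2^n(16s/n)^{s/2}$.
\end{enumerate}
\end{mainB}

The examples in (3) are tensor products of the Iyengar--Walker complexes. So those complexes are optimal up to a constant factor for each tensor factor.

When there is a second grading preserved by the differential, lower bounds can be extracted from a graded Euler characteristic. This is the method of Avramov and Buchweitz \cite{AB} for graded modules and of Deninger and Singhof \cite{DS} for graded Lie algebras. Erman \cite{Er} bounded individual Betti numbers of graded modules of small regularity by means of Boij--S\"oderberg theory. The cochains of an orbit space need not have a second grading, so these methods do not apply. Walker's inequality for complexes needs no such grading, but it gives nothing when the Euler characteristic vanishes.

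Our argument spreads the Koszul complex over $\PP^s$. A ghost argument, as in \cite{Ke,ABIM}, shows that certain evident cycles survive in hypercohomology. On the other hand, the resulting complex of sheaves is filtered by tensor products of the original Koszul complex with homogeneous bundles, whose cohomology is known. Taking direct images of Koszul complexes is the Kempf--Lascoux--Weyman technique \cite{We}, and our complexes are close relatives of the pure resolutions of \cite{EFW,ES}.

\section{Review of Koszul Complexes and Schur Functors}

\subsection{Differential graded modules}
Let $\kk$ be a field of characteristic zero, and fix $\delta\in\{1,-1\}$. Let $R=\kk[x_1,\dots,x_n]$, with each $x_i$ in cohomological degree $1-\delta$, and let $\mm=(x_1,\dots,x_n)$. The case $\delta=1$ is that of ordinary complexes, and $\delta=-1$ is that of torus actions.

Let $V$ have basis $\theta_1,\dots,\theta_n$ in degree $\delta$. The \emph{Koszul complex} of a differential graded (dg) $R$-module $N$ is $K(N)=\Lambda V\otimes N$, with
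\[
d(\omega\otimes z)=(-1)^q\omega\otimes dz+\sum_i\theta_i\omega\otimes x_iz\qquad(\omega\in\Lambda^qV).
\]
The filtration by exterior degree shows that $K$ preserves quasi-isomorphisms. We write
\[
\beta^m(N)=\dim H^m(K(N)),\qquad \beta(N)=\sum_m\beta^m(N).
\]
Projection to exterior degree zero is a chain map $K(N)\to N$. We let $\sigma^a(N)$ denote the rank of the map it induces on $H^a$.

\begin{defn}
A dg $R$-module is \emph{trivial} if it is connected by quasi-isomorphisms to one that is killed by $\mm$. We call $N$ \emph{$s$-filtered} if it is concentrated in finitely many degrees, has finite-dimensional cohomology, and has a chain of dg submodules
\[
0=N_{-1}\subseteq N_0\subseteq\dots\subseteq N_s=N
\]
with trivial subquotients.
\end{defn}

This is a concrete form of having $\kk$-level at most $s+1$ in the sense of \cite{ABIM}. For such $N$ the number $\beta(N)$ is finite.

\subsection{Torus actions}\label{sec:torus}
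Take $\kk=\QQ$ and $\delta=-1$. Let $X$ be a finite $T$-CW complex with finite isotropy groups, and let $N$ be the commutative algebra of polynomial forms on its Borel construction. Then $H(N)=H^*(X/T;\QQ)$. Cocycles representing a basis of $H^2(BT)$ make $N$ a dg $R$-module.

The standard model for the total space of a principal torus bundle is $N\otimes\Lambda(\xi_1,\dots,\xi_n)$ with $d\xi_i=x_i$, and here it computes $H^*(X;\QQ)$; see \cite{AP,FOT}. By self-duality of the Koszul complex,
\begin{equation}\label{eq:betti}
\beta^m(N)=b_{m+n}(X).
\end{equation}

\begin{lem}\label{lem:top}
Let $\delta=-1$. Suppose that $N$ is concentrated in non-negative degrees and that $H(N)$ is finite-dimensional, with top non-zero degree $c\le 2s+1$. Then $N$ is quasi-isomorphic to an $s$-filtered module, and $\sigma^c(N)=\dim H^c(N)$.
\end{lem}
\begin{proof}
The sum of $N^{>c}$ and a complement to the cocycles in $N^c$ is an acyclic dg submodule. The quotient $N'$ lives in degrees $0,\dots,c$. Hence $\mm^{s+1}N'=0$, and the submodules $\mm^iN'$ give the filtration. Each element of degree $c$ in $N'$ is killed by $d$ and by $\mm$, so it is a cocycle in $K(N')$.
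\end{proof}

\subsection{Free complexes}
Now take $\delta=1$, and let $F$ be as in Theorem~\ref{algthm}. Completion changes neither the ranks nor the homology, so we may assume $A=\kk[[x_1,\dots,x_n]]$. We regard $N=\operatorname{Hom}_A(F,A)$ as a dg $R$-module.

\begin{lem}\label{lem:free}
The module $N$ is $s$-filtered. Moreover, $\beta^{n+m}(N)=\rank F_m$ for all $m$, and $\sigma^n(N)=\rank F_0$.
\end{lem}
\begin{proof}
We have $H^{n+m}(N)=\operatorname{Ext}^n_A(H_m(F),A)$, so $N$ has total Loewy length at most $s+1$. Consider the subcomplexes $(\cdots\to N^{a-1}\to E\to0)$, where $E$ is the preimage in the cocycles of a non-zero module $\mm^iH^a(N)$. They form a chain with at most $s+1$ members. Replace the largest by $N$, to which it is quasi-isomorphic. Each subquotient has cohomology in a single degree, killed by $\mm$, and so is trivial.

Since the $x_i$ form a regular sequence, $K(N)$ is quasi-isomorphic to $(N/\mm N)[-n]$. This gives the formula for $\beta^{n+m}$, by minimality.

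Finally, let $a$ be the least degree with $H^a(N)\ne0$. Then $K(N)$ has no cohomology below degree $a$, and $H^a(K(N))$ maps isomorphically onto the socle of $H^a(N)$, which is non-zero. Hence $a=n$ and $\sigma^n(N)=\beta^n(N)$.
\end{proof}

\subsection{Schur functors}
Let $W$ be a vector space of dimension $s+1$. We write $\Sch_\nu$ for the Schur functor of highest weight $\nu$, and $\nu'$ for the transpose of a partition $\nu$. Our reference is \cite[Chapters 2 and 4]{We}. The Cauchy formula is
\begin{equation}\label{eq:cauchy}
\Lambda^j(V\otimes W)=\bigoplus_{|\nu|=j}\Sch_{\nu'}V\otimes\Sch_\nu W.
\end{equation}
It also holds with a vector bundle in place of $W$.

\begin{defn}
A \emph{node vector} is a sequence $\by=(y_0,\dots,y_s)$ of integers with $0\le y_0<\dots<y_s\le n+s$. Its \emph{weights} are
\[
w_i(\by)=\binom{n+s}{y_i}^{-1}\prod_{k\ne i}\frac{y_k}{|y_k-y_i|}\qquad(0\le i\le s).
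\]
We put $\nu(\by)=(y_s-s,\dots,y_1-1,y_0)$ and $D(\by)=\dim\Sch_{\nu(\by)'}V$.
\end{defn}

The partitions $\nu(\by)$ are exactly those with at most $s+1$ rows and at most $n$ columns. The hook-content formula gives
\begin{equation}\label{eq:dim}
D(\by)=\prod_{i<k}(y_k-y_i)\prod_{k=0}^s\frac{(n+k)!}{y_k!\,(n+s-y_k)!}>0.
\end{equation}

Let $\PP$ be the projective space of lines in $W$, with tautological sequence
\[
0\to\OO(-1)\to W\otimes\OO\to Q\to0.
\]

\begin{proposition}[Bott; see {\cite[\S4.1]{We}}]\label{bott}
Let $\lambda=(\lambda_1,\dots,\lambda_s)$ be a partition and $m$ an integer. Consider the $s+1$ numbers $\lambda_1+s,\dots,\lambda_s+1,m$. If two are equal, then $\Sch_\lambda Q\otimes\OO(-m)$ has no cohomology. Otherwise, write their decreasing rearrangement as $\nu+(s,\dots,1,0)$, and let $i$ be the number of them that are less than $m$. Then the only non-zero cohomology group is
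\[
H^i(\PP,\Sch_\lambda Q\otimes\OO(-m))=\Sch_\nu W.
\]
\end{proposition}

\section{The comparison map}

Both main theorems come from the following inequality.

\begin{theorem}\label{interp}
If $N$ is $s$-filtered, then for every integer $a$ and every node vector $\by$,
\[
\sigma^a(N)\ \le\ \sum_{i=0}^s w_i(\by)\,\beta^{a+\delta y_i-i}(N).
\]
\end{theorem}

\begin{remark}
The product in $w_i(\by)$ is the absolute value at $0$ of the $i$th Lagrange polynomial for the nodes $\by$. So the theorem is analogous to the bound for a polynomial of degree $s$ at $0$ in terms of its values at $s+1$ points. Equality can occur. For the product of the Hopf actions on $S^3\times S^3$, take $n=s=2$, $a=4$ and $\by=(1,2,4)$. The right side is then $\frac23b_5+\frac13b_3+\frac13b_0=1$.
\end{remark}

In this section we construct a map to hypercohomology on $\PP$ and prove that it is injective. The proof of Theorem~\ref{interp} is completed in Section~\ref{sec:comp}.

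\subsection{Setup}
Choose a basis $e_0,\dots,e_s$ of $W$, with dual basis $t_0,\dots,t_s$. Put
\[
S=\kk[t_0,\dots,t_s],\qquad U=V\otimes W,\qquad \Theta_i=\sum_{k=0}^s(\theta_i\otimes e_k)\,t_k\in U\otimes S_1.
\]
The elements $\Theta_i$ are $\GL(W)$-invariant and anticommute in $\Lambda U\otimes S$. The grading of $S$ is auxiliary and does not contribute to cohomological degree.

\begin{defn}
For a dg $R$-module $N$, a graded $S$-module $L$ and an integer $j$, set
\[
\Phi_j(N,L)=\bigoplus_q\Lambda^qU\otimes L_{q-j}\otimes N,
\]
with $\Lambda^qU$ in degree $\delta q$ and with differential $(-1)^qd_N+\sum_i\Theta_i\otimes x_i$. We write $G_j=\Phi_j(N,S)$. The same formula for the differential defines a complex of sheaves
\[
\GG_j=\bigoplus_q\Lambda^qU\otimes\OO(q-j)\otimes N
\]
on $\PP=\operatorname{Proj}S$.
\end{defn}

The functor $\Phi_j$ is exact in each variable. It preserves quasi-isomorphisms in $N$, since the filtration by $q$ is finite. The maps $S_m\to H^0(\PP,\OO(m))$ induce the $\GL(W)$-equivariant \emph{comparison map}
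\[
\gamma:H(G_j)\to\HH(\PP,\GG_j).
\]

\subsection{Injectivity}
This is the only step that uses the filtration of $N$.

\begin{proposition}\label{inj}
If $N$ is $s$-filtered, then $\gamma$ is injective.
\end{proposition}
\begin{proof}
Let $C^p=\bigoplus_{k_0<\dots<k_p}S[(t_{k_0}\cdots t_{k_p})^{-1}]$, for $0\le p\le s$, be the terms of the \v Cech complex. The total complex of $\Phi_j(N,C^\bullet)$ computes $\HH(\PP,\GG_j)$, and $\gamma$ is induced by $S\to C^\bullet$.

The complex $0\to S\to C^0\to\dots\to C^s\to0$ is exact except at $C^s$. It therefore breaks into short exact sequences of graded $S$-modules
\[
0\to Z^p\to C^p\to Z^{p+1}\to0\qquad(0\le p\le s),\qquad Z^0=S.
\]
These give connecting maps
\[
\partial_p:H(\Phi_j(N,Z^{p+1}))\to H(\Phi_j(N,Z^p)),
\]
which are natural in $N$. The cone of $S\to C^\bullet$ is quasi-isomorphic to $Z^{s+1}[-s]$. The resulting long exact sequence identifies $\ker\gamma$ with the image of $\partial_0\partial_1\cdots\partial_s$.

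Suppose first that $\mm N=0$. Then $\Phi_j(N,L)$ depends only on the graded vector space $L$. Our short exact sequences split as sequences of graded vector spaces, so every $\partial_p$ vanishes. By naturality, the same holds for every trivial $N$.

We now show by induction on $k$ that a composite of $k$ consecutive maps $\partial_p$ vanishes whenever $N$ has a filtration with $k$ trivial subquotients. Let $N'$ be the next-to-last term of the filtration. For $u\in H(\Phi_j(N,Z^{p+1}))$, the class $\partial_pu$ maps to zero in $H(\Phi_j(N/N',Z^p))$, since $N/N'$ is trivial. It therefore comes from $H(\Phi_j(N',Z^p))$, where the remaining $k-1$ maps kill it. Taking $k=s+1$ gives $\ker\gamma=0$.
\end{proof}

\section{Computations on $\PP$}\label{sec:comp}

Throughout this section $N$ is $s$-filtered. For a finite-dimensional representation $E$ of $\GL(W)$, let $[E:\by]$ denote the multiplicity of $\Sch_{\nu(\by)}W$ in $E$. We bound such a multiplicity in $H(G_j)$ from both sides.

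\subsection{An upper bound}

\begin{proposition}\label{upper}
Each $H(G_j)$ is finite-dimensional. If $\by$ is a node vector and $j=|\nu(\by)|$, then for every $a$,
\[
[H^{a+\delta j}(G_j):\by]\ \le\ D(\by)\sum_{i=0}^sw_i(\by)\,\beta^{a+\delta y_i-i}(N).
\]
\end{proposition}
\begin{proof}
By Proposition~\ref{inj}, it suffices to prove both statements for $\HH(\PP,\GG_j)$. We use the exact sequence
\[
0\to V\otimes\OO(-1)\to U\otimes\OO\to V\otimes Q\to0.
\]
For $0\le p\le q$, let the $p$th step of a filtration of $\Lambda^qU\otimes\OO$ be the image of $\Lambda^{q-p}(V\otimes\OO(-1))\otimes\Lambda^pU$. For $p>q$, let it be the whole bundle. The $p$th subquotient is
\[
\Lambda^{q-p}V\otimes\OO(p-q)\otimes\Lambda^p(V\otimes Q).
\]
Multiplication by $\Theta_i$ is multiplication by $\theta_i$ through the subbundle $V\otimes\OO(-1)$. Hence we obtain a finite equivariant filtration of $\GG_j$ by subcomplexes, with subquotients isomorphic to
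\[
K(N)[-\delta p]\otimes_\kk\bigl(\Lambda^p(V\otimes Q)\otimes\OO(p-j)\bigr).
\]
The differential acts only on the first factor. By \eqref{eq:cauchy}, the hypercohomology of this subquotient in degree $a+\delta j$ is
\begin{equation}\label{eq:piece}
\bigoplus_i\bigoplus_{|\lambda|=p}H^{a+\delta m-i}(K(N))\otimes\Sch_{\lambda'}V\otimes H^i(\PP,\Sch_\lambda Q\otimes\OO(-m)),
\end{equation}
where $m=j-p$. This proves finite-dimensionality. By the long exact sequences of the filtration, the desired multiplicity is at most the sum over $p$ of the multiplicities in \eqref{eq:piece}.

By Proposition~\ref{bott}, the last factor in \eqref{eq:piece} is $\Sch_{\nu(\by)}W$ exactly when
\[
m=y_i\quad\text{and}\quad\{\lambda_1+s,\dots,\lambda_s+1\}=\{y_k:k\ne i\}.
\]
So each $i$ contributes at most one term. If $y_k=0$ for some $k\ne i$, there is no such partition $\lambda$, and also $w_i(\by)=0$. Otherwise, apply \eqref{eq:dim} with $s-1$ in place of $s$ and with nodes $y_k-1$, $k\ne i$. This gives
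\[
\frac{\dim\Sch_{\lambda'}V}{D(\by)}=\frac{y_i!\,(n+s-y_i)!}{(n+s)!}\prod_{k\ne i}\frac{y_k}{|y_k-y_i|}=w_i(\by).\qedhere
\]
\end{proof}

\subsection{A lower bound}

\begin{proof}[Proof of Theorem~\ref{interp}]
Put $j=|\nu(\by)|$. The substitution $\theta_i\mapsto\Theta_i$ is a chain map $K(N)\to G_0$ with $\GL(W)$-invariant image. Left multiplication by an element of $\Lambda^jU$ maps $G_0$ to $G_j$ and commutes with the differential up to the sign $(-1)^j$. The augmentation $S\to\kk$ gives a chain map $G_j\to\Phi_j(N,\kk)=\Lambda^jU\otimes N$. Together these give equivariant maps
\[
\Lambda^jU\otimes H^a(K(N))\to H^{a+\delta j}(G_j)\to\Lambda^jU\otimes H^a(N).
\]
The composite is the identity of $\Lambda^jU$ tensored with a map of rank $\sigma^a(N)$. By \eqref{eq:cauchy},
\[
[H^{a+\delta j}(G_j):\by]\ \ge\ D(\by)\,\sigma^a(N).
\]
Compare this with Proposition~\ref{upper} and divide by $D(\by)$.
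\end{proof}

\section{The total Betti number}

We now average Theorem~\ref{interp} over a family of node vectors. The necessary estimates are in the appendix. For $1\le s\le n$ put
\[
B(n,s)=2^n\Bigl(\frac{s}{1024\,n}\Bigr)^{s/2}.
\]

\subsection{Filtered modules}

\begin{proposition}\label{total}
If $N$ is $s$-filtered and $1\le s\le n$, then $\beta(N)\ge B(n,s)\,\sigma^a(N)$ for every $a$.
\end{proposition}
\begin{proof}
If $n<3s$, then $B(n,s)<8^s32^{-s}<1$, and the claim follows from $\beta^a(N)\ge\sigma^a(N)$.

Otherwise, sum the inequality of Theorem~\ref{interp} over the set $\YY$ of Lemma~\ref{lem:prog}. The members of $\YY$ are translates of one another. So for fixed $i$, they involve distinct degrees $a+\delta y_i-i$. Therefore
\[
|\YY|\,\sigma^a(N)\le\beta(N)\sum_{i=0}^s\max_{\by\in\YY}w_i(\by)\le\frac{|\YY|\,\beta(N)}{B(n,s)}.\qedhere
\]
\end{proof}

For fixed $s$ we can use all of $H^a(N)$, at the cost of a constant.

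\begin{proposition}\label{allcoh}
For each $s\ge1$ there is an $n_0(s)$ with the following property. If $n\ge n_0(s)$ and $N$ is $s$-filtered, then $\beta(N)\ge2^{-s-2}B(n,s)\dim H^a(N)$ for every $a$.
\end{proposition}
\begin{proof}
Let $\by\in\YY$ and $j=|\nu(\by)|$. Apply $\Phi_j(N,-)$ to the Koszul resolution of the $S$-module $\kk$, whose terms are $\Lambda^bW^*\otimes S(-b)$. Since $\Phi_j(N,S(-b))=G_{j+b}$, we get
\[
D(\by)\dim H^a(N)\le\sum_{b=0}^{s+1}[\Lambda^bW^*\otimes H^{a+\delta j+b}(G_{j+b}):\by].
\]
For large $n$, the vector $\by+\mathbf u$ is a node vector for every $\mathbf u\in\{0,1\}^{s+1}$. Write $|\mathbf u|=\sum_i u_i$. By Pieri's rule and Proposition~\ref{upper}, the right side is at most
\[
\sum_{\mathbf u}\sum_{i=0}^sD(\by+\mathbf u)\,w_i(\by+\mathbf u)\,\beta^{a+(1-\delta)|\mathbf u|+\delta(y_i+u_i)-i}(N).
\]
As $n\to\infty$, the entries of $\by$ are $n/2+O(\sqrt n)$ and their differences tend to infinity. By \eqref{eq:dim} and the definition of the weights, $D(\by+\mathbf u)/D(\by)$ and $w_i(\by+\mathbf u)/w_i(\by)$ tend to $1$ uniformly on $\YY$. Their product is thus at most $2$ for large $n$. Divide by $D(\by)$ and sum over $\YY$ as before, treating each of the $2^{s+1}$ vectors $\mathbf u$ separately.
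\end{proof}

\subsection{Almost free actions}

\begin{theorem}\label{mainthm}
Let $T=(S^1)^n$, and let $X$ be a non-empty finite $T$-CW complex with finite isotropy groups. Suppose that $H^i(X/T;\QQ)=0$ for $i>2s+1$, where $1\le s\le n$. Then $\dim H^*(X;\QQ)\ge B(n,s)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:top}, we may replace the module $N$ of Section~\ref{sec:torus} by an $s$-filtered one, and $\sigma^c(N)\ge1$ in the top degree $c$. Apply Proposition~\ref{total} and \eqref{eq:betti}.
\end{proof}

\begin{cor}\label{cor:exact}
In the situation of Theorem~\ref{mainthm}, suppose that $n\ge n_0(s)$. Then
\[
\dim H^*(X;\QQ)\ge2^{-s-2}B(n,s)\max_ab_a(X/T).
\]
In particular, $X$ satisfies the Toral Rank Conjecture if some Betti number of $X/T$ is at least $2^{s+2}(1024n/s)^{s/2}$.
\end{cor}
\begin{proof}
Use Proposition~\ref{allcoh} in place of Proposition~\ref{total}.
\end{proof}

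\begin{cor}
Let $\mathfrak g$ be a Lie algebra over $\kk$ whose center $\mathfrak z$ has dimension $n$ and codimension at most $2s+1$, where $1\le s\le n$. Then $\dim H^*(\mathfrak g)\ge B(n,s)$.
\end{cor}
\begin{proof}
Let $N$ be the Chevalley--Eilenberg complex of $\mathfrak g/\mathfrak z$, with the $x_i$ acting by the components of the extension cocycle. Then $K(N)$ is a shift of the Chevalley--Eilenberg complex of $\mathfrak g$. Apply Lemma~\ref{lem:top} and Proposition~\ref{total}.
\end{proof}

\section{Ranks of Free Complexes}

\begin{theorem}\label{algthm}
Let $A$ be a regular local ring of dimension $n$ containing $\QQ$, and let $1\le s\le n$. Let $F=(F_0\leftarrow F_1\leftarrow\cdots)$ be a minimal finite free complex with $F_0\ne0$ and total Loewy length at most $s+1$.
\begin{enumerate}
\item For $0\le m\le n$ we have $\rank F_m\ge \rank F_0\cdot\binom nm\big/\binom{m+s}{s}$.
\item The total rank of $F$ is at least $B(n,s)$.
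\item Some such $F$ has total rank at most $2^n(16s/n)^{s/2}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $N$ as in Lemma~\ref{lem:free}. For (1), apply Theorem~\ref{interp} with $a=n$ and $y_i=m+i$. Every Betti number on the right is then $\beta^{n+m}(N)=\rank F_m$, and Lemma~\ref{lem:consec} gives the sum of the weights. Part (2) follows from Proposition~\ref{total}.

For (3), the Koszul complex on a regular system of parameters suffices when $n\le16s$. Suppose that $n>16s$, and put $k=\lfloor n/(2s)\rfloor$. We use the construction of \cite{IW}.

Let $P$ be the Koszul resolution of $\QQ$ over a polynomial ring in $2k$ variables. Contraction with a constant symplectic form is a chain map $P\to P$ of homological degree $-2$. Its cone $P'$ has homology $\QQ$ in each of two adjacent degrees, and no other homology. Modulo the variables, this contraction is the lowering operator of the Lefschetz $\mathfrak{sl}_2$-action on $\Lambda\QQ^{2k}$. Its kernel and cokernel both have dimension $\binom{2k}k+\binom{2k}{k-1}$. So a minimal model of $P'$ has rank
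\[
\binom{2k+2}{k+1}\le\frac{4^{k+1}}{\sqrt{\pi(k+1)}}\le2^{2k}\sqrt{\frac{16s}{n}},
\]
where we used $k+1\ge n/(2s)$.

Now tensor, over $\QQ$, $s$ copies of $P'$ in disjoint sets of variables and the Koszul resolution in the remaining $n-2ks$ variables. By the K\"unneth formula, the homology is killed by all the variables and occupies $s+1$ degrees. Extend scalars along the flat map $\QQ[x_1,\dots,x_n]\to A$ given by a regular system of parameters. A minimal model of the result, suitably shifted, has the required properties.
\end{proof}

\begin{remark}
The complexes in (3) can be regraded so that the $x_i$ have degree two. Their cohomology then lies in degrees $0,3,\dots,3s$. Thus an argument using only the $H^*(BT)$-module structure of the equivariant cochains cannot remove the polynomial loss from Theorem~\ref{mainthm}. We do not claim that the theorem is sharp for spaces.
\end{remark}

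\section{Appendix: Two binomial lemmas}

\begin{lem}\label{lem:consec}
If $0\le m\le n$ and $\by=(m,m+1,\dots,m+s)$, then
\[
\sum_{i=0}^sw_i(\by)=\binom{m+s}{s}\Big/\binom nm.
\]
\end{lem}
\begin{proof}
If $m=0$, then $w_0=1$ and the other weights vanish. If $m\ge1$, the definition gives
\[
w_i(\by)=\frac{(m+s)!\,(n-m)!}{(n+s)!}\binom{m-1+i}{i}\binom{n-m+s-i}{s-i}.
\]
The sum over $i$ of the products of binomial coefficients is the coefficient of $z^s$ in $(1-z)^{-m}(1-z)^{-(n-m+1)}$. This coefficient is $\binom{n+s}s$, and the result follows.
\end{proof}

\begin{lem}\label{lem:prog}
Let $s\ge1$ and $n\ge3s$. There is a non-empty set $\YY$ of node vectors, all translates of one another, such that
\[
\sum_{i=0}^s\max_{\by\in\YY}w_i(\by)\le\frac{|\YY|}{B(n,s)}.
\]
For fixed $s$ and $n\to\infty$, the entries of these vectors are $n/2+O(\sqrt n)$, and the differences of consecutive entries tend to infinity.
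\end{lem}
\begin{proof}
Put $M=n+s$, so that $4s\le M\le4n/3$. Let $J$ be the set of integers $y$ with $|2y-M|\le\sqrt{sM}$. Then $J\subseteq[M/4,3M/4]$ and $|J|\ge\lfloor\sqrt{sM}\rfloor$. Put $q=\lfloor\frac12\sqrt{M/s}\rfloor$. Then $q\ge1$, $q\ge\frac14\sqrt{M/s}$ and $2sq\le|J|$.

Let $\YY$ consist of the progressions $(y,y+q,\dots,y+sq)$ contained in $J$. The last assertion of the lemma is clear. Since $\sqrt{sM}\ge2$,
\[
|\YY|=|J|-sq\ge\tfrac12\lfloor\sqrt{sM}\rfloor\ge\tfrac13\sqrt M.
\]

Let $h$ be the binary entropy function. We use the standard estimates $\binom My\ge2^{Mh(y/M)}/\sqrt{2M}$ (see \cite[Chapter 10, Lemma 7]{MS}) and $h(u)\ge1-(2u-1)^2$. For $y\in J$ they give
\[
\binom My\ge\frac{2^{M-s}}{\sqrt{2M}}=\frac{2^n}{\sqrt{2M}}.
\]
For $\by\in\YY$ we also have
\[
\prod_{k\ne i}\frac{y_k}{|y_k-y_i|}\le\frac{(3M/4)^s}{q^s\,i!\,(s-i)!}\le\frac{(3\sqrt{sM})^s}{i!\,(s-i)!}.
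\]
Sum over $i$, and use $6\sqrt{sM}\le7\sqrt{sn}$ and $s!\ge e(s/e)^s$. This gives
\[
\frac1{|\YY|}\sum_{i=0}^s\max_{\by\in\YY}w_i(\by)\le\frac{3\sqrt2}{2^n}\cdot\frac{(7\sqrt{sn})^s}{s!}\le\frac{21\sqrt2\,(7e)^{s-1}}{2^n}\Bigl(\frac ns\Bigr)^{s/2}.
\]
Both $21\sqrt2$ and $7e$ are less than $32$, so the right side is at most $1/B(n,s)$.
\end{proof}

\end{document}
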